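# The hydrodynamic limit of interacting Brownian particles in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Brownian particles on a $d$-dimensional torus, at fixed density and temperature, interacting through a pair potential. We prove that under diffusive scaling the empirical density converges to the solution of $\partial_t\rho=\Delta P(\rho)$, where $P$ is the thermodynamic pressure. The result holds in every dimension, at every density and every positive temperature, with no assumption on phase transitions. It covers all hypersingular Riesz potentials $|z|^{-s}$, $s>d$, potentials of Lennard-Jones type, and a class of bounded repulsive potentials. The convergence is uniform in time exactly when the mean density is not interior to an interval of phase coexistence. The limit was previously known in dimension one, and only conditionally in higher dimensions. The new ingredient is that small entropy production forces the microscopic stress tensor to be uniformly elliptic up to a controlled error, which prevents it from concentrating.

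## 1. Introduction

### 1.1. The result

Fix $d\ge1$ and a radial pair potential $V(z)=v(|z|)$ of one of the following types.

**(A) Singular core.** $v\in C^2(0,\infty)$, and there are $s,\gamma>d$ and $c>0$ such that $-rv'(r)\ge cr^{-s}$ for small $r$, while $|v|+r|v'|+r^2|v''|$ is $O(r^{-s})$ as $r\to0$ and $O(r^{-\gamma})$ as $r\to\infty$. Put $m=1+s/d$.

**(B) Soft repulsion.** $V\in C_c^2(\mathbb R^d)$, $v'\le0$ and $v''(0)<0$. Put $m=2$.

Type (A) contains all Riesz potentials with $s>d$ and, for $d\le5$, the Lennard-Jones potential $r^{-12}-r^{-6}$. Both types are invariant under multiplication by positive constants, so we absorb the inverse temperature into $V$.

Consider $N$ particles on $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$. A *bond* is a triple $b=(i,j,z)$ with $i<j$, $z\in\mathbb R^d$ and $z\equiv x_i-x_j$ modulo $L\mathbb Z^d$. The energy and the dynamics are
$$H=\sum_bV(z),\qquad dx_i=-\nabla_iH\,dt+\sqrt2\,dB_i .\tag{1.1}$$
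The Gibbs probability measure $\mu\propto\exp(-H)$ is reversible. We let $N,L\to\infty$ with $N/L^d\to\bar\rho\in(0,\infty)$, and study the measure
$$\pi^N_t=L^{-d}\sum_i\delta_{x_i(L^2t)/L}\qquad\text{on }\mathbb T=\mathbb T_1 .$$

Let $\psi(\rho)$ be the free energy per unit volume at density $\rho$, defined in (T) below. The pressure $P=\rho\psi'-\psi$ is continuous and nondecreasing. It is constant on intervals of phase coexistence. A *weak solution* of
$$\partial_t\rho=\Delta P(\rho)\tag{1.2}$$
is a weakly continuous path of nonnegative measures on $\mathbb T$ that belongs to $L^m((0,T)\times\mathbb T)$ for all $T$ and solves (1.2) in distributions.

Initial laws $f_0^N$ are *admissible with profile* $\rho_0$ if the relative entropy satisfies $\operatorname{Ent}(f^N_0|\mu)=O(N)$ and $\pi_0^N$ converges weakly, in probability, to the deterministic measure $\rho_0$. Every bounded profile of mass $\bar\rho$ has admissible initial laws (Section 5.2). Let $\mathbf d$ be the bounded Lipschitz distance.

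**Theorem 1.** *Let $d\ge1$ and $\bar\rho>0$, and let $V$ be of type (A) or (B).*

*(i) For admissible initial laws with profile $\rho_0$, equation (1.2) has a unique weak solution $\rho$ starting from $\rho_0$, and for every $T<\infty$*
$$\lim_{N\to\infty}\mathbb E\sup_{t\le T}\mathbf d(\pi^N_t,\rho_t)=0 .$$

*(ii) The uniform-in-time convergence*
$$\lim_{N\to\infty}\ \sup_{t\ge0}\ \mathbb E\,\mathbf d(\pi_t^N,\rho_t)=0$$
*holds for all admissible initial laws if and only if $P$ is not constant on any neighbourhood of $\bar\rho$.*

For exchangeable particles this gives propagation of chaos: the law of $k$ rescaled particles at time $t$ converges to $(\rho_t/\bar\rho)^{\otimes k}$.

For $V=\sigma^{-1}|z|^{-s}$ and $L^d=N$, the rescaled particles $y_i(t)=x_i(\sigma L^2t)/L$ form the periodic Riesz gas
$$dy_i=-N^{-s/d}\sum_{j\ne i}\nabla|\cdot|_{\rm per}^{-s}(y_i-y_j)\,dt+\sqrt{2\sigma}\,dB_i .$$
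Theorem 1 identifies its limit for all $d$, all $s>d$ and all $\sigma>0$.

### 1.2. Previous results

*Riesz gases with $s<d$.* Guillin, Le Bris and Monmarché [GLM] proved uniform-in-time propagation of chaos for one-dimensional log and Riesz gases with vanishing noise and $s<1$. In their notation this is $\alpha=s+1<2$, and they argued that $\alpha=2$ is critical. For $s<d$ the limit is of mean-field type. It is known in all dimensions through the modulated energy method [Se, NRS, BJW], with uniform-in-time results in [CRS].

*Riesz gases with $s\ge d$.* Here nearby particles dominate the force, and the microscopic arrangement determines the limit. Without noise and for $d=1$, convergence to a porous medium equation was proved by Oelschläger [O] for special data, and recently by McSwiggen and Serfaty [MS] for well-prepared data. The latter describe the problem as open for $d\ge2$. Their proof, like that of [GLM], uses the ordering and convexity that are special to dimension one.

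*Short-range Brownian particles.* Varadhan [Va] derived (1.2) in dimension one for bounded repulsive potentials of compact support; see also [U1]. In higher dimensions, Uchiyama [U2] proved the virial theorem and derived (1.2) conditionally on an unproved a priori bound. Unconditional results for $d\ge2$ concern equilibrium fluctuations [Sp], or moderate interactions, in which each particle has a diverging number of neighbours [O, Mod]. The problem is reviewed in [FLR].

To our knowledge, Theorem 1 is the first unconditional derivation of (1.2) from (1.1) in any dimension $d\ge2$. We do not obtain a rate of convergence, and we do not treat the whole space, the borderline exponent $s=d$, or zero temperature.

### 1.3. The idea

The drift of $\pi^N_t$ is the double divergence $\nabla^2:S=\sum_{\alpha,\beta}\partial_\alpha\partial_\beta S_{\alpha\beta}$ of a microscopic stress tensor $S$. Following the entropy method [GPV, Va], we want to replace $S$ by $P(\rho)\,\mathrm{Id}$. The obstacle is that entropy bounds $S$ only in $L^1$. A vanishing fraction of the particles could carry a finite fraction of the stress, for instance along a strongly compressed chain. For $d\ge2$, force balance does not exclude this.

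Such a chain, however, buckles: it is unstable under a transverse displacement of a single particle. We make this quantitative and show that small entropy production makes the locally averaged stress uniformly elliptic, up to an error bounded in $L^q$ for some $q>1$ (Lemma 3.2). An approximate force balance at every scale controls $\nabla^2:S$ (Lemma 3.1). Elliptic regularity then bounds the stress in $L^q$.

The gain of integrability for elliptic tensors with controlled divergence is a known analytic principle [FS, Sr, GRS]. What is new is that the particle system satisfies its hypotheses. The force balance also gives a two-block estimate directly for the pressure, so phase transitions cause no difficulty.

### 1.4. Results used without proof

We use the $L^p$ boundedness of Riesz transforms, standard facts on reversible diffusions [FOT], and two classical theorems. Write
$$Z_k(\Lambda)=\frac1{k!}\int_{\Lambda^k}\exp\Big(-\sum_{i<j}V(y_i-y_j)\Big)dy .$$

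**(T) Thermodynamic limit and continuity of the pressure** ([R1, §3.4], [R2]). Let $V$ be superstable, continuous away from $0$, and $O(|z|^{-\gamma})$ at infinity with $\gamma>d$. There is a continuous convex function $\psi$ on $[0,\infty)$, of class $C^1$ on $(0,\infty)$ and with $\psi(0)=0$, such that for every parallelepiped $\Lambda$
$$|\ell\Lambda|^{-1}\log Z_k(\ell\Lambda)\to-\psi(\rho)\quad\text{whenever }\ell\to\infty\text{ and }k/|\ell\Lambda|\to\rho\in[0,\infty).$$
Our potentials are superstable by Lemma 2.1.

**(E) Pucci's equation** ([CC, Chapters 3 and 6–9]). Let $0<\kappa<1$ and $\mathcal M(X)=\inf\{A:X\mid\kappa\,\mathrm{Id}\le A\le\kappa^{-1}\mathrm{Id}\}$. Let $B'\Subset B$ be balls, $d<p<\infty$ and $\varphi\in C_c^\infty(B)$. There is $\Phi\in C^2(B)$ with $\mathcal M(\nabla^2\Phi)=\varphi$ and $\|\Phi\|_{W^{2,p}(B')}\le C\|\varphi\|_{L^p}$, where $C$ does not depend on $\varphi$. This follows by applying the Evans–Krylov theorem, the Alexandrov–Bakelman–Pucci bound and Caffarelli's $W^{2,p}$ estimate to the solution with zero boundary values.

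## 2. Deterministic estimates

### 2.1. Notation

After changing the unit of length, we may assume that $-rv'\ge cr^{-s}$ on $(0,2]$ in case (A), and that $v=0$ on $[1/2,\infty)$ in case (B).

* In case (A), let $w(r)=r^{-s}$ for $r\le1$ and $w(r)=r^{-\gamma}$ for $r>1$. Let $r_i$ be the minimum of $1$ and the distance from $x_i$ to the nearest other particle.
* In case (B), let $w=1_{[0,1]}$, $r_i=1$, $s=0$ and $\gamma=d+1$.

In both cases $|V|+|z||\nabla V|+|z|^2|\nabla^2V|\le Cw(|z|)$. Configurations always lie in the open set $\Omega=\{H<\infty\}$, and $L$ is large. Constants $c,C>0$ never depend on $N$, $L$ or the configuration.

For a bond $b=(i,j,z)$ write $|b|=|z|$, $w_b=w(|z|)$ and $\delta_b=\int_0^1\delta_{x_j+\theta z}\,d\theta$. Define
$$\eta=\sum_i\delta_{x_i},\qquad S=\eta\,\mathrm{Id}-\sum_b z\otimes\nabla V(z)\,\delta_b,$$
$$\mathcal E=N+\sum_bw_b,\qquad\bar{\mathcal E}=1+L^{-d}\mathcal E .$$
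The *stress* $S$ is a symmetric matrix-valued measure of total variation at most $C\mathcal E$. For a smooth vector field $u$ on $\mathbb T_L$,
$$\int\nabla u:dS=\sum_i\big(\operatorname{div}u(x_i)-u(x_i)\cdot\nabla_iH\big).\tag{2.1}$$

We write $\langle F\rangle=L^{-d}\int_{\mathbb T_L}F$ and $\|F\|_p=\langle|F|^p\rangle^{1/p}$. Convolutions use ordinary Lebesgue measure, and kernels are periodized.

Let $g_t$ be the kernel of $\exp(t\Delta)$. Let $\chi_0$ be the probability density proportional to $\exp(-|x|)$, and set
$$\chi=\chi_0*g_1,\qquad n=\eta*\chi,\qquad\chi_i=\chi(\cdot-x_i),\qquad\chi_b=\delta_b*\chi .$$
Since $|\nabla\chi|\le\chi$, translating $\chi$ by a bounded vector changes it by a bounded factor. In particular $\chi_i$, $\chi_j$ and $\chi_b$ are comparable when $b=(i,j,z)$ has $|b|\le2$.

### 2.2. Counting bonds

*Packing, in case (A).* Assign each bond to an endpoint with the smaller value of $r_i$. The other endpoints of the bonds assigned to $i$, lifted to $\mathbb R^d$, are at distance at least $r_i$ from $x_i$ and from each other. At most $C(R/r_i)^d$ of them lie within distance $R$ of $x_i$. Summing over dyadic shells gives
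$$\sum_{b\text{ assigned to }i}w_b\le Cr_i^{-s},\qquad\sum_{b\text{ assigned to }i}\min(w_b,1)\le Cr_i^{-d}.\tag{2.2}$$

*Pigeonhole, in both cases.* By *cells of size $r$* we mean a partition into congruent cubes of diameter in $[r/2,r]$. Write $k_\square$ for the number of particles in a cell and $x_\square$ for its centre. For fixed $r_*\in(0,1]$,
$$\sum_{|b|\le2}\chi_b\le C(r_*)\Big(n+\sum_{|b|\le r_*}\chi_b\Big).\tag{2.3}$$
Indeed, take cells of size $r_*$. Since $k_\square k_{\square'}\le k_\square^2+k_{\square'}^2$, the left side is at most $C\sum_\square k_\square^2\chi(\cdot-x_\square)$. Now use $k^2=k+2\binom k2$.

**Lemma 2.1.**

(a) $c\mathcal E-CN\le H\le C\mathcal E$.

(b) If a cube $\square$ of diameter at most $1$ contains $k$ particles, then $k^m\le C\big(k+\sum_{b\subset\square}w_b\big)$.

(c) $\sum_bw_b\min(1,|b|/\ell)\le\epsilon_\ell\,\mathcal E$, with constants $\epsilon_\ell\to0$ as $\ell\to\infty$.

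Parts (a) and (b) also hold, with the same proofs, for finite configurations in $\mathbb R^d$.

*Proof.* (a) The upper bound is clear. In case (A), (2.2) shows that $\mathcal E$ is comparable to $\sum_ir_i^{-s}$. Since $v\ge cw-C\min(w,1)$, we get $H\ge c\mathcal E-C\sum_ir_i^{-d}$. We conclude with $r^{-d}\le\epsilon r^{-s}+C_\epsilon$. In case (B), $v\ge c1_{[0,r_*]}$ for some $r_*$, and we integrate (2.3) over the torus.

(b) In case (B) this is immediate. In case (A), for large $k$, divide the cube into at most $k/2$ subcubes of diameter at most $Ck^{-1/d}$. At least $k/2$ pairs share a subcube, and each contributes at least $ck^{s/d}$.

(c) Bonds with $|b|\le\sqrt\ell$ contribute at most $\ell^{-1/2}\mathcal E$. Using cells of size $1$, the others contribute at most $C\ell^{(d-\gamma)/2}\sum_\square k_\square^2$. By (b), $\sum_\square k_\square^2\le C\mathcal E$. ∎

**Lemma 2.2.** With $P(0)=0$, the pressure is continuous and nondecreasing on $[0,\infty)$, and
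$$c\rho^m-C\le P(\rho)\le C(1+\rho^m).\tag{2.4}$$

*Proof.* Consider $k=\rho|\Lambda|$ particles in a large cube $\Lambda$. By Lemma 2.1 and Jensen's inequality, their energy is at least $|\Lambda|(c\rho^m-C\rho)$. Since $|\Lambda|^k/k!\le\exp|\Lambda|$, we get $\psi\ge c\rho^m-C$. Confining the particles to distinct, well-separated balls of radius $c\rho^{-1/d}$ centred on a grid gives $\psi\le C(1+\rho^m)$.

By convexity of $\psi$, the function $P$ is nonnegative and nondecreasing, and
$$\theta\psi(\rho)-\psi(\theta\rho)\le P(\rho)\le\psi(2\rho)-2\psi(\rho)\qquad(0<\theta<1).$$
This gives continuity at $0$ and, for a small fixed $\theta$, the bounds (2.4). ∎

### 2.3. Local fields

Fix a smooth function $\zeta$ with $1_{[0,1]}\le\zeta\le1_{[0,2]}$ on $[0,\infty)$. Define on $\mathbb T_L$ the local energy $e$, the core stress $\Sigma$ and a lower-order field $a$:
$$e=1+n+\sum_b\zeta(|b|)|b|^{-s}\chi_b,\qquad\Sigma=-\sum_b\zeta(|b|)\,z\otimes\nabla V(z)\,\chi_b,$$
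$$a=1+n+\sum_{|b|>1}w_b(\chi_b+\chi_i+\chi_j).$$
The definitions give
$$0\le\Sigma\le Ce\,\mathrm{Id},\qquad|S*\chi-\Sigma|\le Ca,\qquad|S|*\chi\le C(e+a),\tag{2.5}$$
as well as $\|e\|_1+\|a\|_1\le C\bar{\mathcal E}$ and $\|e\|_\infty\le CL^d\bar{\mathcal E}$. For a unit vector $\xi$, write $\partial_{i,\xi}=\xi\cdot\nabla_i$.

**Lemma 2.3.** Let $q_0=m/2$ in case (A) and $q_0=2$ in case (B), so that $q_0>1$.

(a) $n^m\le Ce$ and $\langle a^{q_0}\rangle\le C\bar{\mathcal E}$.

(b) $r_i\big(|\nabla_ie|+|\nabla_i\Sigma|\big)\le Ce$ for every $i$.

(c) There are $c_0,C_0>0$ such that, for every unit vector $\xi$,
$$-\sum_ir_i^2\,\chi_i\,\partial^2_{i,\xi}H\ \ge\ c_0e-C_0\,\Sigma\xi\cdot\xi-C_0a .$$

*Proof.* (a) With cells of size $1$, Jensen's inequality and Lemma 2.1(b) give $n^m\le C\sum_\square k_\square^m\chi(\cdot-x_\square)\le Ce$. This settles case (B), where $a=1+n$.

In case (A), note that $n(y)n(y+z')\ge c\sum_b1_{\{|y-x_j|\le1,\ |z'-z|\le1\}}$. Hence, for $\theta\in[0,1]$,
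$$\sum_{|b|>1}w_b\,\chi(x-x_j-\theta z)\le C\int_{\mathbb R^d}\frac{\big[\chi*\big(n\,n(\cdot+z')\big)\big](x-\theta z')}{(1+|z'|)^{\gamma}}\,dz' .$$
By the Minkowski and Cauchy–Schwarz inequalities, the $L^{m/2}$ norm of the right side is at most $C\|n\|_m^2$. Thus $\langle a^{m/2}\rangle\le C(1+\langle n^m\rangle)\le C\bar{\mathcal E}$.

(b) We have $|\nabla_i\chi_b|\le\chi_b$. In case (A), differentiating the other factors costs at most $C/|b|\le C/r_i$. In case (B), their derivatives are bounded. So the left side is at most $C\big(n+\sum_{|b|\le2}|b|^{-s}\chi_b\big)$, which is at most $Ce$ by (2.3) with $r_*=1$.

(c) We have $\partial_{i,\xi}^2H=\sum_{b\ni i}\partial_\xi^2V(z)$. With $r=|z|$ and $\hat z=z/r$,
$$-\partial_\xi^2V(z)=-\frac{v'}r-\Big(v''-\frac{v'}r\Big)(\hat z\cdot\xi)^2,\qquad\Sigma\xi\cdot\xi=\sum_b\zeta(r)\,(-rv')\,(\hat z\cdot\xi)^2\chi_b .$$

In case (A), for $r\le1$, we have $-\partial_\xi^2V\ge cr^{-s-2}-Cr^{-s-2}(\hat z\cdot\xi)^2$. Keep only the nearest neighbour in the positive terms, and use $r_i\le|b|$ in the negative ones. This gives
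$$-r_i^2\partial^2_{i,\xi}H\ge c(r_i^{-s}-1)-C\sum_{b\ni i,\,|b|\le1}|b|^{-s}(\hat z\cdot\xi)^2-C\sum_{b\ni i,\,|b|>1}w_b .$$
Multiply by $\chi_i$ and sum over $i$. The claim follows because $r^{-s}\le C(-rv')$ on $(0,1]$ and, by (2.2), $e\le C(1+\sum_ir_i^{-s}\chi_i)$.

In case (B), $-v'/r\ge c1_{[0,r_*]}$ for some $r_*$. The continuous function $v''-v'/r$ vanishes wherever $rv'$ does. This is clear at $r=0$, and any other zero of $v'$ is a maximum of $v'$. By compactness, for every $\epsilon>0$,
$$v''-v'/r\le\epsilon1_{[0,1]}+C_\epsilon(-rv').$$
By (2.3), the left side of (c) is therefore at least $ce-Ca-C\epsilon e-C_\epsilon'\,\Sigma\xi\cdot\xi$. Take $\epsilon$ small. ∎

From now on, fix $q$ with
$$0<q-1\le\min\Big(\frac1{2d},\,1-\frac1{q_0}\Big).$$
Since $e\ge1$, Young's inequality gives
$$\langle a\,e^{q-1}\rangle\le\langle a^{q_0}+e\rangle\le C\bar{\mathcal E}.\tag{2.6}$$

## 3. The stress does not concentrate

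Let $H^1(\mu)$ be the space of $u\in H^1_{\rm loc}(\Omega)$ with $u,\nabla u\in L^2(\mu)$. The subspace $C_c^\infty(\Omega)$ is dense. To see this, truncate $u$, cut it off near collisions, and mollify. The cutoff is needed only in case (A). Its cost tends to zero because $\exp(-H)$ vanishes faster than any power of the distance to the collision set.

For a probability law $f=h\mu$ with $\sqrt h\in H^1(\mu)$, put $F_i=\nabla_i\log h$. The entropy production, or Fisher information, is
$$\mathcal I(f)=4\int|\nabla\sqrt h|^2d\mu=\mathbb E_f\sum_i|F_i|^2 .$$
It is convex in $f$. Fix $K$, and let $\mathcal A_L$ be the class of such laws, with any number of particles, that satisfy
$$\mathbb E_f\,\bar{\mathcal E}^2\le K,\qquad\mathcal I(f)\le KL^{d-2}.$$
In Sections 3 and 4, $\mathbb E=\mathbb E_f$ with $f\in\mathcal A_L$, and constants may depend on $K$. In particular $N\le CL^d$.

Let $Q=(-\ell/2,\ell/2)^d$ and $\iota_\ell=\ell^{-d}1_Q$. Theorem 1 will follow from the following static result.

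**Theorem 2.** *(a) For all $f\in\mathcal A_L$ we have $\mathbb E\big(\|e\|_q+\|a\|_q\big)\le C$.*

*(b) The stress is asymptotically equal to the pressure:*
$$\lim_{\delta\to0}\limsup_{\ell\to\infty}\limsup_{L\to\infty}\sup_{f\in\mathcal A_L}\mathbb E\,\big\|S*\iota_\ell-P(\eta*g_{\delta L^2})\,\mathrm{Id}\big\|_1=0 .$$

This section proves (a). The approximation above, applied to $\sqrt h$ and followed by normalization, makes both $\mathcal I(f)$ and $\mathbb E\bar{\mathcal E}^2$ converge. By Fatou's lemma, and after doubling $K$, we may therefore assume in this section that $\sqrt h\in C_c^\infty(\Omega)$. This justifies the integrations by parts below.

### 3.1. Force balance at every scale

**Lemma 3.1.** Let $D_t=t\,\nabla^2:(S*g_t)$. For $1\le t\le L^2$,
$$\mathbb E\|D_t\|_q\le C\big(t^{-d/4}+(t/L^2)^{1/8}\big).$$

*Proof.* Fix $x$. Let $u=t\nabla g_t(\cdot-x)$ and $\partial_u=\sum_iu(x_i)\cdot\nabla_i$. Then $D=D_t(x)$ is the quantity (2.1). Integration by parts in the particle positions gives, for locally Lipschitz $G$,
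$$\mathbb E[DG]=-\mathbb E[\partial_uG]-\mathbb E\Big[G\sum_iu(x_i)\cdot F_i\Big].\tag{3.1}$$
With the notation $[u]_b=u(x_i)-u(x_j)$,
$$\partial_uD=\sum_i(u\cdot\nabla\operatorname{div}u)(x_i)-\sum_b\Big(\nabla^2V(z)[u]_b\cdot[u]_b+\nabla V(z)\cdot[(u\cdot\nabla)u]_b\Big).$$
Write each difference as an integral along the bond, and integrate over $x$. For $t\le L^2$ we have $\int|\nabla^kg_t|\le Ct^{-k/2}$ and $|\nabla^kg_t|\le Ct^{-(d+k)/2}$. Therefore
$$\int_{\mathbb T_L}|\partial_uD|\,dx\le C\mathcal E\int_{\mathbb T_L}\big(|\nabla u|^2+|u||\nabla^2u|\big)\le C\mathcal E\,t^{-d/2}.$$

Put $\tau=t/L^2$ and $R=\tau^{-1/4}$. Use (3.1) with $G=\max(-R,\min(D,R))$, and average over $x$. We have $\int|u|\le C\sqrt t$ and $\mathbb E\sum_i|F_i|\le\sqrt{N\mathcal I(f)}\le CL^{d-1}$. Hence $X=\langle\min(D_t^2,R|D_t|)\rangle$ satisfies
$$\mathbb EX\le C\big(t^{-d/2}+R\tau^{1/2}\big)=C\big(t^{-d/2}+\tau^{1/4}\big).$$

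Finally, $\|D_t\|_\infty\le C\tau^{-d/2}\bar{\mathcal E}$ and $d(q-1)\le1/2$, so $\|D_t\|_\infty^{q-1}\le CR\,\bar{\mathcal E}^{q-1}$. Splitting according to whether $|D_t|\le R$ gives
$$\|D_t\|_q\le X^{1/2}+C\bar{\mathcal E}^{1-1/q}X^{1/q}.$$
Since $q\le2$ and $\mathbb EX\le C$, Hölder's inequality yields $\mathbb E\|D_t\|_q\le C(\mathbb EX)^{1/2}$. ∎

For $1\le t_1\le t_2\le L^2$, let $J_{t_1,t_2}=\int_{t_1}^{t_2}D_t\,dt/t$. This field has mean zero. By the heat equation and Lemma 3.1,
$$\Delta J_{t_1,t_2}=\nabla^2:\big(S*(g_{t_2}-g_{t_1})\big),\qquad\mathbb E\|J_{t_1,t_2}\|_q\le C\big(t_1^{-d/4}+(t_2/L^2)^{1/8}\big).\tag{3.2}$$
By Fatou's lemma, (3.2) holds for every $f\in\mathcal A_L$.

### 3.2. Stability implies ellipticity

**Lemma 3.2.** Let $\kappa=c_0/(6C_0)$. Let $\mathcal N$ be the random set of points of $\mathbb T_L$ where the smallest eigenvalue of $\Sigma$ is less than $\kappa e$. Then $\mathbb E\|e1_{\mathcal N}\|_q\le C$.

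*Proof.* Fix a unit vector $\xi$ and write $\partial=\partial_{i,\xi}$. For a Lipschitz function $\phi$ with compact support in $\Omega$, integration by parts gives
$$\int\big((\partial\phi)^2+\phi^2\partial^2H\big)d\mu=\int(\partial\phi-\phi\,\partial H)^2d\mu\ge0 .$$
Taking $\phi=G\sqrt h$, we obtain the stability inequality
$$\mathbb E\big[-G^2\partial^2_{i,\xi}H\big]\le2\,\mathbb E|\nabla_iG|^2+\tfrac12\,\mathbb E\big[G^2|F_i|^2\big].\tag{3.3}$$

Let $\theta$ be a Lipschitz function with $1_{(-\infty,2\kappa]}\le\theta\le1_{(-\infty,3\kappa]}$. At a fixed point $x$, set
$$\Theta=\theta\Big(\frac{\Sigma\xi\cdot\xi}e\Big)\min\big(e^{(q-1)/2},L\big),\qquad G_i=r_i\,\chi_i^{1/2}\,\Theta .$$
By (2.5) and Lemma 2.3(b), $r_i|\nabla_i\Theta|\le Ce^{(q-1)/2}$. Since $r_i\le1$ and $|\nabla_ir_i|\le1$,
$$|\nabla_iG_i|^2\le C\chi_ie^{q-1},\qquad G_i^2\le L^2\chi_i .$$
Apply (3.3) to $G_i$, sum over $i$, and use Lemma 2.3(c). Where $\Theta\ne0$ we have $C_0\Sigma\xi\cdot\xi\le c_0e/2$. Since $n\le a$, we get
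$$\frac{c_0}2\,\mathbb E[\Theta^2e]\le C\,\mathbb E[a\,e^{q-1}]+L^2\,\mathbb E\sum_i\chi_i|F_i|^2 .$$
Average over $x$. The first term on the right is bounded by (2.6). The second becomes $L^{2-d}\mathcal I(f)\le C$. So $\mathbb E\langle\Theta^2e\rangle\le C$.

Because $0\le\Sigma\le Ce\,\mathrm{Id}$, there is a fixed finite set of unit vectors such that, at each point of $\mathcal N$, one of them satisfies $\Sigma\xi\cdot\xi\le2\kappa e$. Summing over this set shows that
$$X=\big\langle1_{\mathcal N}\,e\min(e^{q-1},L^2)\big\rangle$$
has $\mathbb EX\le C$. The bound $e\le CL^d\bar{\mathcal E}$ implies $e^{q-1}\le C\bar{\mathcal E}^{q-1}\min(e^{q-1},L^2)$. Hence
$$\|e1_{\mathcal N}\|_q\le C\bar{\mathcal E}^{1-1/q}X^{1/q}\le C(\bar{\mathcal E}+X).$$
Taking expectations finishes the proof. ∎

### 3.3. Ellipticity implies integrability

**Lemma 3.3.** Let $0<\kappa'<1$. Let $\Gamma$ be a bounded measurable symmetric matrix field on $\mathbb T_L$ with $\kappa'e\,\mathrm{Id}\le\Gamma\le\kappa'^{-1}e\,\mathrm{Id}$. If $\nabla^2:\Gamma=\nabla^2:\Gamma'$ in distributions, then
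$$\|e\|_q\le C(d,q,\kappa')\big(\|e\|_1+\|\Gamma'\|_q\big).$$

*Proof.* The statement uses only that $e$ is a bounded positive function, and it is invariant under dilation. So we may take $L=1$.

Let $p=q/(q-1)>d$ and $0\le\varphi\in C_c^\infty(B_{1/8})$. Take $\Phi$ from (E) with constant $\kappa'$, $B=B_{3/8}$ and $B'=B_{1/4}$. By Morrey's inequality, $|\Phi|+|\nabla\Phi|\le C\|\varphi\|_p$ on $B'$. Let $0\le\vartheta\in C_c^\infty(B')$ equal $1$ on $B_{1/8}$. Since $\Gamma:\nabla^2\Phi\ge e\varphi$,
$$\Gamma:\nabla^2(\vartheta\Phi)\ge e\varphi-Ce\|\varphi\|_p .$$
Integrating and using the equation,
$$\int e\varphi\le\int\Gamma':\nabla^2(\vartheta\Phi)+C\|e\|_1\|\varphi\|_p\le C\big(\|\Gamma'\|_q+\|e\|_1\big)\|\varphi\|_p .$$
By duality this bounds $e$ in $L^q(B_{1/8})$. Cover the torus by finitely many such balls. ∎

*Proof of Theorem 2(a).* Since $q\le q_0$, Lemma 2.3(a) gives $\mathbb E\|a\|_q\le C$.

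The field $\Gamma=\Sigma+\kappa e1_{\mathcal N}\mathrm{Id}$ satisfies $\kappa e\,\mathrm{Id}\le\Gamma\le Ce\,\mathrm{Id}$. Since $\chi=\chi_0*g_1$, (3.2) gives $\nabla^2:\Gamma=\nabla^2:\Gamma'$ with
$$\Gamma'=\chi_0*\big(S*g_{L^2}-J_{1,L^2}\,\mathrm{Id}\big)+(\Sigma-S*\chi)+\kappa e1_{\mathcal N}\mathrm{Id}.$$
We have $|S*g_{L^2}|\le C\bar{\mathcal E}$. Together with (3.2), (2.5) and Lemma 3.2, this gives $\mathbb E\|\Gamma'\|_q\le C$. Now apply Lemma 3.3. ∎

## 4. The stress equals the pressure

Call a nonnegative quantity *negligible* if it vanishes under the operation $\lim_{\delta\to0}\limsup_{\ell\to\infty}\limsup_{L\to\infty}\sup_{f\in\mathcal A_L}$. Call a random field $Y$ *negligible in measure* if $\mathbb E\langle1_{\{|Y|>\epsilon\}}\rangle$ is negligible for every $\epsilon>0$. For matrices, $|\cdot|$ is here the largest absolute value of an entry.

**Lemma 4.1.** If $Y$ is negligible in measure and $\mathbb E\|Y\|_1^2+\mathbb E\|Y\|_q\le C$, then $\mathbb E\|Y\|_p$ is negligible for $1\le p<q$.

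*Proof.* Split according to whether $\|Y\|_q\le R$. The Hölder and Markov inequalities give
$$\mathbb E\|Y\|_1\le\epsilon+R\big(\mathbb E\langle1_{\{|Y|>\epsilon\}}\rangle\big)^{1-1/q}+CR^{-1/2}.$$
This proves the case $p=1$. The other cases follow by interpolation with $L^q$. ∎

Put
$$n_\ell=\eta*\iota_\ell,\qquad\Pi=P(n_\ell),\qquad Y_\ell=S*\iota_\ell-\Pi\,\mathrm{Id}.$$
For $\ell\ge2$ we have $\iota_\ell\le C\iota_{2\ell}*\chi$. Thus (2.4), (2.5) and Lemma 2.3(a) give
$$|S*\iota_\ell|+n_\ell^m+\Pi\le C\,\iota_{2\ell}*(e+a).\tag{4.1}$$
By Theorem 2(a), all these fields satisfy the moment bounds of Lemma 4.1.

### 4.1. The virial theorem in a box

For $y\in Q^k$, let $H_Q(y)=\sum_{i<j}V(y_i-y_j)$ and $\mathcal E_Q(y)=k+\sum_{i<j}w(|y_i-y_j|)$. Let
$$W(y)=\ell^{-d}\Big(k\,\mathrm{Id}-\sum_{i<j}(y_i-y_j)\otimes\nabla V(y_i-y_j)\Big).$$
Given $M,\epsilon>0$, define the bad set
$$\mathcal B_k=\big\{y\in Q^k:\ \mathcal E_Q(y)\le M\ell^d,\ \ |W(y)-P(k/\ell^d)\mathrm{Id}|>\epsilon\big\}.$$
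The next lemma is a finite-volume form of the virial theorem (compare [Va, U2]). It rests on the fact that the free energy does not depend on the shape of the container.

**Lemma 4.2.** Given $M$ and $\epsilon$, there are $\alpha>0$ and $\lambda\in(0,1)$ such that, for all large $\ell$ and all $k\le M\ell^d$,
$$\frac1{k!}\int_{\mathcal B_k}\exp(-H_Q)\le\exp(-\alpha\ell^d)\,Z_k(\lambda Q).$$

*Proof.* Put $\rho=k/\ell^d$ and $\Psi(\sigma)=-\sigma\psi(\rho/\sigma)$, so that $\Psi'(\sigma)=P(\rho/\sigma)$. By (T), for each fixed matrix $G$ with $\det G>0$,
$$\log Z_k(GQ)=\ell^d\big(\Psi(\det G)+o(1)\big)\qquad(\ell\to\infty).$$
The error is uniform in $\rho\in[0,M]$, because (T) holds along all sequences.

The set $\mathcal B_k$ is the union of $2d^2$ subsets $\mathcal B^A_k$ on which $W:A>P(\rho)\operatorname{tr}A+\epsilon$, where $\pm A$ runs over the matrix units. On such a subset, Taylor's formula gives for small $\tau>0$
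$$k\log\det(\mathrm{Id}+\tau A)-\sum_{i<j}V\big((\mathrm{Id}+\tau A)(y_i-y_j)\big)\ge-H_Q(y)+\ell^d\big(\tau\,W:A-CM\tau^2\big).$$
Changing variables $y_i\mapsto(\mathrm{Id}+\tau A)y_i$, we obtain
$$\frac1{k!}\int_{\mathcal B_k^A}\exp(-H_Q)\le Z_k\big((\mathrm{Id}+\tau A)Q\big)\exp\Big(-\ell^d\big(\tau P(\rho)\operatorname{tr}A+\tau\epsilon-CM\tau^2\big)\Big).$$
Since $P$ is continuous, $\Psi(\det(\mathrm{Id}+\tau A))=\Psi(1)+\tau P(\rho)\operatorname{tr}A+o(\tau)$, uniformly in $\rho\le M$. For a small fixed $\tau$, the right side above is therefore at most $\exp\big(\ell^d(\Psi(1)-\tau\epsilon/2+o(1))\big)$.

Choose $\lambda<1$ such that $\Psi(\lambda^d)\ge\Psi(1)-\tau\epsilon/4$ for all $\rho\le M$, and take $\alpha=\tau\epsilon/8$. ∎

### 4.2. One block

**Proposition 4.3.** $\mathbb E\|Y_\ell\|_p$ is negligible for $1\le p<q$.

*Proof.* Averaging $f$ over translations preserves $\mathcal A_L$ and $\mathbb E\|Y_\ell\|_p$. So assume that $f$ is translation invariant. By Lemma 4.1, it suffices to show that $f(|Y_\ell(0)|>2\epsilon)$ is negligible for every $\epsilon>0$. Fix $\epsilon$ and $M$, and take $\alpha,\lambda$ from Lemma 4.2.

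*Step 1: a likely event.* Let $y$ be the configuration in $Q$, with $k$ particles, and let $\omega$ be the configuration outside. Define
$$\mathcal E_\partial=\sum_{b\not\subset Q}w_b\big(\delta_b(Q)+1_Q(x_i)+1_Q(x_j)\big),\qquad\Xi(\omega)=\sum_{x'}|x'|^{-\gamma}.$$
The first sum is over bonds whose segment is not contained in $Q$. The second is over all lifts to $\mathbb R^d$ of the particles of $\omega$.

The contribution of a bond to $\mathcal E_\partial$, integrated over all translates of $Q$, is at most $Cw_b\ell^d\min(1,|b|/\ell)$. Translation invariance and Lemma 2.1(c) therefore give
$$\mathbb E\mathcal E_Q\le C\ell^d,\qquad\mathbb E\mathcal E_\partial\le C\epsilon_\ell\ell^d,\qquad\mathbb E\,\Xi\le C\ell^{d-\gamma}.$$
Let $\mathcal G$ be the event that
$$\mathcal E_Q\le M\ell^d,\qquad\mathcal E_\partial\le M\epsilon_\ell\ell^d,\qquad\Xi\le M\ell^{d-\gamma},$$
and that no particle is within distance $\ell^{-d}$ of $\partial Q$. Then $f(\mathcal G^c)\le C/M+C/\ell$.

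On $\mathcal G$ we have $|S*\iota_\ell(0)-W(y)|\le CM\epsilon_\ell$. So for large $\ell$, the event $\mathcal G\cap\{|Y_\ell(0)|>2\epsilon\}$ is contained in $\mathcal G\cap\{y\in\mathcal B_k\}$.

*Step 2: the boundary interaction.* Fix the set of labels of the particles in $Q$, with $1\le k\le M\ell^d$; note that $\mathcal B_0$ is empty. Fix $\omega$ with $\Xi(\omega)\le M\ell^{d-\gamma}$. Write $H=H_Q(y)+U(y,\omega)+H'(\omega)$, where $H'$ collects the bonds with both endpoints outside $Q$. On $\mathcal G$ we have $|U|\le CM\epsilon_\ell\ell^d$.

Bonds that join two particles of $Q$ around the torus contribute at most $Ck^2L^{-\gamma}$ to $|U|$, which is at most $1$ for large $L$. If $y_i\in\lambda Q$ and $x'\notin Q$, then $|y_i-x'|\ge c(1-\lambda)|x'|$. Hence, for large $\ell$,
$$|U|\le1+C_\lambda M^2\ell^{2d-\gamma}=o(\ell^d)\qquad\text{on }(\lambda Q)^k.\tag{4.2}$$
For fixed $\ell$, the same argument bounds $|U|$ on each compact subset of $Q^k$, uniformly in $\omega$ and $L$.

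*Step 3: a local Poincaré inequality.* The open set $O=\{y\in Q^k:H_Q<\infty\}$ is connected, except in case (A) with $d=1$. In that case we argue separately on each of its $k!$ components. By symmetry, the ratios of integrals below are unchanged.

The points of $\mathcal B_k$ with no particle within $\ell^{-d}$ of $\partial Q$ form a relatively compact subset of $O$. Choose a smooth connected domain $O'\Subset O$, independent of $\omega$ and $L$, that contains this subset and carries at least half of $\int_{(\lambda Q)^k}\exp(-H_Q)$.

Let $\nu$ be the probability measure on $O'$ with density proportional to $\exp(-H_Q-U)$. This density is bounded above and below uniformly in $\omega$ and $L$. So $\nu$ satisfies a Poincaré inequality with a constant $C_\ell$ that depends on $\ell,M,\epsilon$, but not on $\omega$ or $L$.

Let $\mathcal B(\omega)=\{y\in\mathcal B_k:(y,\omega)\in\mathcal G\}\subset O'$. By Lemma 4.2 and (4.2), for large $\ell$,
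$$\nu(\mathcal B(\omega))\le2\exp\big(CM\epsilon_\ell\ell^d+o(\ell^d)-\alpha\ell^d\big)\le\exp(-\alpha\ell^d/2).$$
Split $\sqrt{h(\cdot,\omega)}$ into its $\nu$-mean and the remainder. The Poincaré inequality gives
$$\int_{\mathcal B(\omega)}h\,d\nu\le2\exp(-\alpha\ell^d/2)\int h\,d\nu+2C_\ell\int|\nabla_y\sqrt h|^2d\nu .$$

The measure $\nu$ is $\mu$ conditioned on the labels in $Q$, on $\omega$, and on $y\in O'$. Integrating over $\omega$ and summing over the sets of labels, we get
$$f\big(\mathcal G\cap\{y\in\mathcal B_k\}\big)\le2\exp(-\alpha\ell^d/2)+C_\ell\,\mathbb E\sum_i1_Q(x_i)|F_i|^2 .$$
By translation invariance, the last expectation equals $(\ell/L)^d\mathcal I(f)\le K\ell^dL^{-2}$. Let $L\to\infty$, then $\ell\to\infty$, then $M\to\infty$. ∎

### 4.3. Two blocks

**Proposition 4.4.** Let $g=g_{\delta L^2}$ and $\operatorname{osc}(x)=\int g(y)\,|\Pi(x-y)-\Pi(x)|\,dy$. Then $\mathbb E\|\operatorname{osc}\|_1$ is negligible.

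*Proof.* Fix $p\in(1,q)$. The operator $\mathcal R\Gamma=\Delta^{-1}\nabla^2:\Gamma$ is a sum of double Riesz transforms. It is bounded on $L^p(\mathbb T_L)$ uniformly in $L$, and $\mathcal R(\phi\,\mathrm{Id})=\phi-\langle\phi\rangle$.

Take $t_1=\ell$ and $t_2=\delta^{1/2}L^2$ in (3.2), and convolve with $\iota_\ell$. This gives
$$\Pi*(g_{t_2}-g_{t_1})=J_{t_1,t_2}*\iota_\ell-(\mathcal RY_\ell)*(g_{t_2}-g_{t_1}).$$
Moreover $\int|\iota_\ell-\iota_\ell*g_\ell|\le C\ell^{-1/2}$, so
$$\|\Pi-\Pi*g_{t_1}\|_1\le2\|Y_\ell\|_1+C\ell^{-1/2}\bar{\mathcal E}.$$
By (3.2) and Proposition 4.3, $\mathbb E\|\Pi-\Pi*g_{t_2}\|_1$ is negligible. Finally,
$$\|\Pi(\cdot-y)-\Pi\|_1\le2\|\Pi-\Pi*g_{t_2}\|_1+C|y|\,t_2^{-1/2}\bar{\mathcal E}.$$
After integration against $g(y)\,dy$, the last term is at most $C\delta^{1/4}\bar{\mathcal E}$. ∎

The density $n_\ell$ may still oscillate inside an interval on which $P$ is constant. The next lemma shows that this is harmless.

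**Lemma 4.5.** For all $M,\epsilon>0$ there is $\epsilon'>0$ with the following property. If $u\in[0,M]$ and a random variable $X\ge0$ satisfies $\mathbb E|P(X)-P(u)|\le\epsilon'$, then $|P(\mathbb EX)-P(u)|\le\epsilon$.

*Proof.* Otherwise there are $u_j\to u$ and $X_j$ such that $P(X_j)\to P(u)$ in $L^1$, while $P(\mathbb EX_j)$ stays away from $P(u)$. By Lemma 2.2, $\Lambda=P^{-1}(P(u))$ is a compact interval, and $\operatorname{dist}(X_j,\Lambda)\to0$ in probability. This distance is at most $C(1+P(X_j))$, so it is uniformly integrable and tends to $0$ in mean. By convexity, $\operatorname{dist}(\mathbb EX_j,\Lambda)\to0$. Hence $P(\mathbb EX_j)\to P(u)$, a contradiction. ∎

*Proof of Theorem 2(b).* Apply Lemma 4.5 with $u=n_\ell(x)$ and $X=n_\ell(x-y)$, where $y$ has density $g$. Since $\langle1_{\{n_\ell>M\}}\rangle\le C/M$, Proposition 4.4 shows that $P(n_\ell*g)-\Pi$ is negligible in measure.

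We have $P(n_\ell*g)\le C(1+n_\ell^m*g)$. So by (4.1) and Lemma 4.1, $\mathbb E\|P(n_\ell*g)-\Pi\|_1$ is negligible.

The fields $n_\ell*g$ and $\eta*g$ are bounded by $C_\delta$ and differ by at most $C_\delta\ell/L$. Hence $P(n_\ell*g)-P(\eta*g)\to0$ uniformly as $L\to\infty$. Proposition 4.3 completes the proof. ∎

## 5. Proof of Theorem 1

### 5.1. The limit equation

For mean-zero $u$ on $\mathbb T$, write $\|u\|_{-1}^2=\int u(-\Delta)^{-1}u$. The next lemma is the classical $H^{-1}$ argument [Vz]. Positivity supplies the integrability that it requires.

**Lemma 5.1.** Let $\rho,\tilde\rho$ be weak solutions of mass $\bar\rho$ with initial data in $L^2$. Then for all $t$
$$\|\rho_t-\tilde\rho_t\|_{-1}^2+2\int_0^t\!\!\int\big(P(\rho)-P(\tilde\rho)\big)(\rho-\tilde\rho)=\|\rho_0-\tilde\rho_0\|_{-1}^2.\tag{5.1}$$
In particular, weak solutions with data in $L^2$ are unique.

*Proof.* Denote spatial convolution with $g_\epsilon$ by a superscript $\epsilon$. Since $\partial_t\rho^\epsilon=\Delta P(\rho)^\epsilon$, identity (5.1) holds with $\rho,\tilde\rho,P(\rho),P(\tilde\rho)$ replaced by their mollifications. For the constant solution $\tilde\rho=\bar\rho$ it gives
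$$\int_0^t\!\!\int P(\rho)^\epsilon\rho^\epsilon\le\tfrac12\|\rho_0-\bar\rho\|_{-1}^2+\bar\rho\int_0^t\!\!\int P(\rho).$$
The integrand on the left is nonnegative, so $\rho P(\rho)$ is integrable by Fatou's lemma. By (2.4), $\rho\in L^{m+1}$ and $P(\rho)\in L^{(m+1)/m}$ in space and time. The same holds for $\tilde\rho$. These exponents are dual, so we may let $\epsilon\to0$ in the mollified identity. ∎

### 5.2. The particle system

The diffusion (1.1), stopped when it leaves $\Omega$, is associated with the closure of the form $\int|\nabla u|^2d\mu$ on $C_c^\infty(\Omega)$. The domain of this closure is $H^1(\mu)$, which contains the constants. Hence, for $\mu$-almost every initial configuration, the diffusion never leaves $\Omega$ [FOT]. If $f_t=h_t\mu$ is its law at time $t$ and $h_0$ is bounded, then
$$\sup h_t\le\sup h_0,\qquad\int_0^\infty\mathcal I(f_t)\,dt\le\operatorname{Ent}(f_0|\mu).\tag{5.2}$$

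*Admissible laws exist.* Let $\rho_0$ be bounded, with mass $\bar\rho$. For a small fixed $r_*$, choose $N$ points of $\mathbb T_L$ at mutual distances at least $3r_*$ whose rescaled empirical measures converge to $\rho_0$. Put one particle uniformly at random in the ball of radius $r_*$ around each point, and label the particles at random.

The resulting law has density at most $\exp(CN)$ with respect to normalized Lebesgue measure, and $H\le CN$ on its support. Together with Lemma 2.1(a), this shows that the Lebesgue average of $\exp(-H)$ lies between $\exp(-CN)$ and $\exp(CN)$. So the law is admissible. By Lemma 2.1(a), the lower bound on this average also gives
$$\mu(\mathcal E>uN)\le\exp\big((C-cu)N\big)\qquad(u>0).\tag{5.3}$$

*Reduction to bounded densities.* For any admissible laws, the entropy bound gives $f_0\big(h_0>\exp(RN)\big)\le C/R$. Condition on the complementary event. For large $R$, this preserves the convergence of $\pi_0^N$, and it changes the law of the whole trajectory by at most $C/R$ in total variation. The distances in Theorem 1 are bounded. So it suffices to prove the convergence statements under the assumption
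$$h_0\le\exp(RN)\quad\text{for some fixed }R.\tag{5.4}$$

By (5.2), the bound (5.4) holds at all times. By (5.3), $\sup_t\mathbb E_{f_t}\bar{\mathcal E}^2\le C$. By (5.2) and convexity, the time average $\bar f=(L^2T)^{-1}\int_0^{L^2T}f_t\,dt$ satisfies $\mathcal I(\bar f)\le RN/(L^2T)$. Thus $\bar f\in\mathcal A_L$, with $K$ depending on $R$ and $T$.

### 5.3. Convergence on bounded time intervals

**Proposition 5.2.** Assume only (5.4). Then the paths $\pi^N$ are tight for locally uniform convergence in $\mathbf d$. Every limit point $\pi$ is almost surely a weak solution of (1.2) of mass $\bar\rho$, and $\sup_t\mathbb E\|\pi_t\|_m^m\le C(R)$.

*Proof.* Let $\phi\in C^\infty(\mathbb T)$, and let $S_t$ be the stress at time $L^2t$. By Itô's formula and (2.1),
$$\int\phi\,d(\pi^N_t-\pi^N_0)=\int_0^t\Big(L^{-d}\!\int(\nabla^2\phi)(x/L):dS_{t'}(x)\Big)dt'+M_t .\tag{5.5}$$
The martingale satisfies $\mathbb E\sup_{t\le T}M_t^2\le C_\phi TL^{-d}$. The drift is at most $C_\phi\bar{\mathcal E}$, so it is bounded in mean square. Its time integral therefore has a $C^{1/2}$ norm that is bounded in probability. Since the masses are bounded, this gives tightness.

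The fields $\eta*g_{\delta L^2}$ and $n*g_{\delta L^2}$ differ by at most $C_\delta/L$, and $\|n\|_m^m\le C\bar{\mathcal E}$. So a limit point satisfies $\mathbb E\|\pi_t*g_\delta\|_m^m\le C(R)$ for all $t$ and $\delta$. Letting $\delta\to0$ gives the $L^m$ bound.

Now consider the bounded continuous functional
$$\mathcal F_\delta(\pi)=\sup_{t\le T}\Big|\int\phi\,d(\pi_t-\pi_0)-\int_0^t\!\!\int_{\mathbb T}P(\pi_{t'}*g_\delta)\,\Delta\phi\,dx\,dt'\Big| .$$
Replacing $S$ by $S*\iota_\ell$ in (5.5) changes the drift by at most $C_\phi\bar{\mathcal E}\ell/L$. Theorem 2(b), applied to $\bar f$, then gives
$$\lim_{\delta\to0}\limsup_{N\to\infty}\mathbb E\mathcal F_\delta(\pi^N)=0 .$$
Hence $\mathbb E\mathcal F_\delta(\pi)\to0$ for every limit point $\pi$.

Almost surely, $\pi*g_\delta\to\pi$ in $L^m((0,T)\times\mathbb T)$, so $P(\pi*g_\delta)\to P(\pi)$ in $L^1$ by Lemma 2.2. Thus $\pi$ satisfies (1.2) tested against $\phi$. It remains to take a countable dense family of functions $\phi$ and integer times $T$. ∎

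For admissible laws, every limit point starts from $\rho_0$. In particular $\rho_0\in L^m\subset L^2$. By Lemma 5.1, the limit is the unique weak solution with this datum. This proves Theorem 1(i).

### 5.4. Uniformity in time

*Sufficiency.* Suppose that $P$ is not constant on any neighbourhood of $\bar\rho$. By monotonicity, either $P>P(\bar\rho)$ on $(\bar\rho,\infty)$ or $P<P(\bar\rho)$ on $[0,\bar\rho)$. For $u\ge0$ of mass $\bar\rho$, put
$$\mathcal D(u)=\int\big(P(u)-P(\bar\rho)\big)(u-\bar\rho).$$

If $\mathcal D(u_j)\to0$, then $u_j\to\bar\rho$ in $L^2$. Indeed, $u_j$ is bounded in $L^{m+1}$ by (2.4). One of $(u_j-\bar\rho)_+$ and $(u_j-\bar\rho)_-$ tends to $0$ in measure, hence in $L^1$. The two have the same integral, so both tend to $0$ in $L^1$, and by interpolation in $L^2$.

Let $\rho$ be a weak solution of mass $\bar\rho$ with $\|\rho_0\|_2\le M$. By (5.1) with $\tilde\rho=\bar\rho$, there is $t\le T$ with $\mathcal D(\rho_t)\le CM^2/T$. Moreover $\|\rho_t-\bar\rho\|_{-1}$ is nonincreasing and dominates $\mathbf d(\rho_t,\bar\rho)$. So for all $M,\epsilon>0$ there is $T$ such that every such solution satisfies
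$$\mathbf d(\rho_t,\bar\rho)\le\epsilon\qquad\text{for all }t\ge T.\tag{5.6}$$

Assume (5.4) and let $t_N\to\infty$. The process restarted at macroscopic time $t_N-T$ still satisfies (5.4). Proposition 5.2, Markov's inequality and (5.6) give
$$\limsup_{N\to\infty}\mathbb E\,\mathbf d(\pi^N_{t_N},\bar\rho)\le\epsilon+C(R)/M .$$
Since $\epsilon$ and $M$ are arbitrary, the limit is zero. Also $\rho_{t_N}\to\bar\rho$ by (5.6). Thus $\mathbb E\,\mathbf d(\pi^N_{t_N},\rho_{t_N})\to0$. Bounded sequences $t_N$ are covered by part (i), so the convergence is uniform in time.

*Necessity.* Suppose that $P$ is constant on an open interval containing $\bar\rho$. Choose a smooth nonconstant $\rho_0$ of mass $\bar\rho$ with values in this interval, and admissible laws with this profile. Then $\rho_t=\rho_0$ for all $t$.

Let $\bar B=N^{-1}\sum_iB_i$. Since $H$ is translation invariant, $(x_i-\sqrt2\bar B)_i$ solves a closed equation driven by $(B_i-\bar B)_i$. It is therefore independent of the Brownian motion $\bar B$. For fixed $N$, it follows that $\mathbb E\pi_t^N$ converges to the constant $N/L^d$ as $t\to\infty$. By convexity of $\mathbf d$,
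$$\liminf_{N\to\infty}\ \sup_{t\ge0}\mathbb E\,\mathbf d(\pi^N_t,\rho_t)\ge\mathbf d(\bar\rho,\rho_0)>0 .$$
This completes the proof of Theorem 1. ∎
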